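\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\DeclareMathOperator{\Pc}{Pc}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\GL}{GL}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cH}{\mathcal H}

\title{The Tits alternative for buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Tits alternative for arbitrary group actions on arbitrary buildings of finite rank. Either the group contains a non-abelian free subgroup with undistorted orbits, or a subgroup of bounded index maps to a lattice $\Z^k$ in such a way that every finitely generated subgroup of the kernel fixes a point. We assume no properness, cocompactness, local finiteness or thickness. It follows that every subgroup of a uniform lattice on a building is virtually abelian or contains $F_2$, and that every subgroup of a split Kac--Moody group over a field is elementary amenable or contains $F_2$. Marquis's local-to-global fixed point conjecture follows in all types.
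\end{abstract}

\maketitle

\section{Introduction}

Abramenko and Brown \cite{AB09} proved that a nontrivial automorphism of a thick building of purely infinite type has unbounded displacement. They deduced that a group of automorphisms with bounded quotient has trivial centre. Their building need not be Euclidean, locally finite or of algebraic origin. The underlying question is what an action on an \emph{arbitrary} building says about the structure of a group. We answer it at the level of the Tits alternative.

Let $\Delta$ be a building of type $(W,S)$ and finite rank $n=|S|$. Let $X$ be its CAT(0) Davis realization, with base point $o$. Write $\tau(g)=\inf_{x\in X}d(x,gx)$ for the translation length of an automorphism $g$. Actions need not be faithful. A \emph{Schottky subgroup} of a group acting on $X$ is a free subgroup of rank two such that, for some $c>0$, every reduced word $w$ of length $k$ satisfies $d(o,wo)\ge ck$. A subgroup is \emph{locally bounded} if each of its finitely generated subgroups fixes a point of $X$, or equivalently stabilizes a spherical residue.

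\begin{mainthm}\label{A}
Let $G$ be any group acting by automorphisms on a building of finite rank $n$. Exactly one of the following holds.
\begin{enumerate}[\rm(a)]
\item $G$ contains a Schottky subgroup.
\item There are a subgroup $G_0\le G$ of index at most $n!\,3^{n^2}$ and a homomorphism $\phi\colon G_0\to\R^n$, with discrete image and locally bounded kernel, such that $\tau(g)=\|\phi(g)\|$ for all $g\in G_0$.
\end{enumerate}
\end{mainthm}

A finitely generated type-preserving group acting on a building of infinite rank stabilizes a residue of finite rank, so the theorem also applies to such groups. By a \emph{uniform lattice} we mean a subgroup of $\Aut(\Delta)$, with $\Delta$ locally finite, that acts properly and cocompactly on $X$.

\begin{maincor}\label{B}
\leavevmode
\begin{enumerate}[\rm(1)]
\item Suppose that the stabilizers in $G$ of spherical residues are finite. Then every subgroup of $G$ contains $F_2$ or is virtually (locally finite)-by-$\Z^k$, with $k\le n$. If these stabilizers have bounded order, for instance if $G$ is a uniform lattice, then every subgroup contains $F_2$ or is virtually $\Z^k$.
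\item Every subgroup of a minimal split Kac--Moody group over a field contains $F_2$ or is elementary amenable. Every finitely generated torsion subgroup is finite.
\item If $G$ is finitely generated and each element fixes a point of $X$, then $G$ fixes a point of $X$.
\item If $G$ is a uniform lattice on a thick building of purely infinite type, then every nontrivial normal subgroup of $G$ contains $F_2$.
\end{enumerate}
\end{maincor}

The bound on the orders in (1) is needed, since $A_5\wr\Z$ acts properly on a product of two trees. Part (3) is the local-to-global fixed point property conjectured by Marquis \cite{Mar}.

A hyperbolic isometry has \emph{rank one} if none of its axes bounds a flat half-plane.

\begin{mainthm}\label{C}
Let $W$ be irreducible, infinite and not affine. Let $G$ be a finitely generated type-preserving group that stabilizes no proper residue and is not as in Theorem~\ref{A}(b). Then $G$ has a Schottky subgroup whose nontrivial elements all have rank one. If moreover $\Delta$ is locally finite and the action is proper, then $G$ is acylindrically hyperbolic.
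\end{mainthm}

The method also covers non-discrete buildings.

\begin{mainthm}\label{D}
Let $X$ be an $n$-dimensional Euclidean building in the sense of Kleiner and Leeb \cite{KL}, so complete but possibly non-discrete. Let a finitely generated group $G$ act by isometries that preserve the types of directions. Then either $G$ contains a Schottky subgroup, or a finite-index subgroup has a homomorphism $\phi$ to $\R^n$ with locally bounded kernel and $\tau(g)=\|\phi(g)\|$.
\end{mainthm}

\subsection*{Previous results}
Tits \cite{Tit} proved the alternative for linear groups. These include Coxeter groups, for which see also \cite{NV}. The theorems of Sageev--Wise \cite{SW} and Caprace--Sageev \cite{CS} on cube complexes cover right-angled buildings. Osajda and Przytycki \cite{OP}, extending work of Ballmann and Brin \cite{BB}, proved the alternative for actions on two-dimensional CAT(0) complexes with stabilizers of bounded order.

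For general buildings, the best result we know is the \emph{weak} Tits alternative of Karpinski, Osajda and Przytycki \cite{KOP}: a uniform lattice is itself virtually abelian or contains $F_2$. See also Stadler \cite{Sta} for the Euclidean case. The weak alternative does not cover subgroups of infinite index.

Corollary~\ref{B}(3) was known for two-dimensional buildings \cite{NOP} and for Euclidean buildings of classical type \cite{HO}. Schillewaert \cite{Sch} recently proved it for all Euclidean buildings, by means of a general criterion for CAT(0) spaces. For groups of bounded exponent it follows from work of Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW}. Caprace and Fujiwara \cite{CF} found rank one elements in sufficiently transitive groups of automorphisms of buildings.

What is new in Theorem~\ref{A} is that it restricts neither the type nor the dimension of the building, and assumes nothing about the action. To our knowledge, even the statement about subgroups of uniform lattices was open.

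\subsection*{Method}
We run a symmetric random walk on a finitely generated subgroup and distinguish two cases by the drift.

If the drift is zero, we combine a theorem of Izeki \cite{Ize} with the ultralimit reduction of fixed points at infinity from \cite[\S2.1]{HIJKW}. This leads to (b).

If the drift is positive, two independent walks leave in asymptotically opposite directions. A closely related observation is used in \cite{HIJKW,Sch} to produce single elements of large order or without fixed points. It does not by itself give a free group, because an almost straight path can turn slowly and close up. Our main contribution is a criterion that prevents this (Section~\ref{s:pingpong}), together with its verification for buildings (Sections~\ref{s:walls} and~\ref{s:positive}). The criterion asks for a gap in the slopes of suitable Busemann functions along a typical ray.

In affine type the gap comes from the fact that almost opposite directions of the same type are opposite. This use of types is inspired by Kapovich, Leeb and Porti \cite{KLP}. In non-affine type the gap comes from the combinatorics of walls. The idea of finding free subgroups with independent random walks goes back to Guivarc'h \cite{Gui} and Aoun \cite{Aou}.

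\section{Preliminaries}

We use \cite{BH} for CAT(0) geometry, and \cite{AB08,Dav} for buildings and their realizations. Rays have unit speed. For $\eta\in\partial X$, the Busemann function $b_\eta$ is normalized by $b_\eta(o)=0$. It is convex and $1$-Lipschitz, and it decreases towards $\eta$.

\subsection{Buildings}
The space $X$ is a complete CAT(0) complex of dimension at most $n$. Every automorphism is elliptic or hyperbolic \cite{Bri}. The set of chambers, with the gallery metric, is equivariantly quasi-isometric to $X$.

We regard chambers as compact subsets of $X$. The chambers containing a given point form a spherical residue. Each spherical residue has a centre, which lies in all of its chambers and is fixed by its stabilizer. We take $o$ to be the centre of a chamber $C_0$.

Apartments are convex copies of the Davis complex $\Sigma$ of $W$. For a chamber $C$, the Weyl distance $\delta(C,\cdot)$ induces a $1$-Lipschitz map $\pi_C\colon X\to\Sigma$. This map is an isometry on each apartment containing $C$, so it preserves distances from points of $C$.

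\begin{lemma}\label{l:margulis}
If $G$ is type-preserving, there are $\varepsilon,D>0$ with the following property.
\begin{itemize}
\item[$(*)$] For every point $x$ there is a point $p$ with $d(x,p)\le D$ that is fixed by every $g\in G$ with $d(x,gx)<\varepsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
Each point of $\Sigma$ has a neighbourhood that meets only the chambers containing that point. By compactness there is $\varepsilon>0$ such that, for each point of the base chamber, all chambers meeting the open $\varepsilon$-ball around it belong to one finite standard parabolic subgroup $W_J$.

Let $x$ lie in a chamber $C$, and take the set $J$ belonging to $\pi_C(x)$. If $d(x,gx)<\varepsilon$, then $\delta(C,gC)\in W_J$. So $g$ stabilizes the $J$-residue of $C$ and fixes its centre $p$. Take $D$ to be at least the diameter of a chamber.
\end{proof}

\subsection{Walls}
Let $\bar o=\pi_{C_0}(o)$. A \emph{wall} $H\subset\Sigma$ is the fixed set of a reflection. It is convex, and its complement has two components, whose closures are convex. We call the components $H^-$ and $H^+$, with $\bar o\in H^-$. The wall \emph{separates} two points if they lie in different components. Let $\#(x,y)$ be the number of walls separating $x$ from $y$.

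A sequence of walls is \emph{nested} if it bounds a strictly monotone sequence of half-spaces. For a set $\cH$ of walls, $\Pc(\cH)$ is the smallest parabolic subgroup containing their reflections. Monotone sequences of parabolic subgroups stabilize, since a proper inclusion changes the rank. For $J\subseteq S$, let $J^\perp$ be the set of $s\in S\smallsetminus J$ that commute with every element of $J$.

We use the following known facts.
\begin{enumerate}
\item[(W1)] There is $\lambda\ge1$ with $\lambda^{-1}d(x,y)-\lambda\le\#(x,y)\le\lambda d(x,y)+\lambda$. This follows from the \v Svarc--Milnor lemma.
\item[(W2)] The walls split into finitely many families, say $q$, of pairwise disjoint walls. One takes the orbits of a torsion-free normal subgroup of finite index \cite[Lemma 2.6]{CM}.
\item[(W3)] If $H,H',H''$ is nested, the reflection in $H'$ lies in $\Pc(\{H,H''\})$ \cite[Lemma 17]{Cap}.
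\item[(W4)] (Grid Lemma of Caprace and Przytycki \cite[Lemma 2.8]{CM}.) There is $N=N(W,S)$ with the following property. Let $\cH,\cH'$ be finite nested sequences, each with more than $2N+1$ terms, such that every wall of $\cH$ meets every wall of $\cH'$. Let $\cH^\circ$ be $\cH$ without its first $N$ and last $N$ terms. Then either $\Pc(\cH)=\Pc(\cH')$ and this group is irreducible affine, or $\Pc(\cH^\circ)$ centralizes $\Pc(\cH')$.
\item[(W5)] If $J\subseteq S$ has no spherical irreducible component and $w^{-1}Jw=J'\subseteq S$, then $J'=J$ and $w\in W_{J\cup J^\perp}$ \cite[Proposition 5.5]{Deo}, \cite[\S3.1]{Kra}.
\end{enumerate}

\subsection{Random walks}
Let a finitely generated group $G$ act isometrically on a complete CAT(0) space $X$. Throughout, $\mu$ is a symmetric probability measure on $G$ whose support is finite and generates $G$. Let $Z_m=\omega_1\cdots\omega_m$, where the $\omega_i$ are independent with law $\mu$. By Kingman's theorem, $d(o,Z_mo)/m$ converges almost surely to a constant $\ell$, the \emph{drift}.
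\begin{enumerate}
\item[(R1)] (Karlsson--Margulis \cite{KM}.) If $\ell>0$, then almost surely there is a unique ray $\rho$ from $o$ such that $d(Z_mo,\rho(\ell m))/m\to0$. We call it the \emph{limit ray}.
\item[(R2)] (Izeki \cite[Theorem A]{Ize}.) If $\ell=0$ and $X$ has finite geometric dimension, then $G$ fixes a point of $\partial X$ or preserves a Euclidean flat, possibly a single point.
\end{enumerate}
Izeki assumes only finite telescopic dimension, which follows from finite geometric dimension \cite[\S2.1]{CL}. An upper bound on the geometric dimension passes to closed convex subsets and to ultralimits \cite[Proposition 6]{IK}.

\section{Free subgroups from a gap in slopes}\label{s:pingpong}

In this section $X$ is any complete CAT(0) space.

\begin{definition}\label{d:gap}
Let $M\subseteq\partial X$ and $0<\sigma_0<1$. A ray $\rho$ from $o$ has an \emph{$(M,\sigma_0)$-gap} if for every sufficiently large $t$ there is a constant $K$ such that, for all $\eta\in M$,
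\[
b_\eta(\rho(t))>\sigma_0t\quad\Longrightarrow\quad b_\eta(\rho(u))\ge u-K\ \text{ for all }u\ge t .
\]
\end{definition}

The constant $K$ may depend on $\rho$ and $t$, but not on $\eta$.

\begin{proposition}\label{p:criterion}
Suppose that $\ell>0$. Let $M\subseteq\partial X$ be $G$-invariant and let $0<\sigma_0<1$. Suppose that, almost surely, the limit ray ends in $M$ and has an $(M,\sigma_0)$-gap. Then $G$ contains a Schottky subgroup. If $M=\partial X$, this subgroup can be chosen so that no axis of any of its elements bounds a flat half-plane.
\end{proposition}

\begin{proof}
Fix $\sigma_0<\sigma<\sigma'<1$. Call an ordered pair $(g,h)\in G^2$ \emph{$m$-good} if
\begin{enumerate}[(i)]
\item some $\eta\in M$ satisfies $b_\eta(go)\le-\sigma\ell m$, and
\item every $\eta\in M$ with $b_\eta(go)\le-\sigma\ell m$ satisfies $b_\eta(ho)\ge\sigma'\ell m$.
\end{enumerate}
Let $Z_m,Z'_m$ be independent walks, with limit rays $\rho,\rho'$.

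\smallskip\noindent\emph{Step 1: the rays are asymptotically opposite.}
Since $\mu$ is symmetric, $Z_m^{-1}Z'_m$ has the same law as $Z_{2m}$. Hence $d(Z_mo,Z'_mo)/m\to2\ell$ in probability. The ratio $d(\rho(t),\rho'(t))/t$ is nondecreasing in $t$, so by (R1) its limit is almost surely $2$. The midpoint $p_t$ of $[\rho(t),\rho'(t)]$ satisfies
\[
d(o,p_t)^2\le t^2-\tfrac14d(\rho(t),\rho'(t))^2 .
\]
Thus $d(o,p_t)/t\to0$ almost surely.

\smallskip\noindent\emph{Step 2: almost surely, $(Z'_m,Z_m)$ is $m$-good for all large $m$.}
Let $e_m$ be the larger of $d(Z_mo,\rho(\ell m))$ and $d(Z'_mo,\rho'(\ell m))$, so that $e_m/m\to0$. Condition (i) holds for large $m$ with $\eta=\rho'(\infty)$.

For (ii), fix $t$ so large that Definition~\ref{d:gap} applies to $\rho$ and $2d(o,p_t)<(\sigma-\sigma_0)t$. Let $\ell m\ge t$, and let $\eta\in M$ satisfy $b_\eta(Z'_mo)\le-\sigma\ell m$. Convexity along $\rho'$ gives
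\[
b_\eta(\rho'(t))\le\frac t{\ell m}\,b_\eta(\rho'(\ell m))\le-\sigma t+\frac{te_m}{\ell m}.
\]
Convexity along $[\rho(t),\rho'(t)]$ then gives
\[
b_\eta(\rho(t))\ge2b_\eta(p_t)-b_\eta(\rho'(t))\ge\sigma t-2d(o,p_t)-\frac{te_m}{\ell m}.
\]
For large $m$ the right side exceeds $\sigma_0t$. The gap then yields $b_\eta(Z_mo)\ge\ell m-K-e_m$, which is at least $\sigma'\ell m$ for large $m$. The lower bounds required of $m$ do not depend on $\eta$. This proves (ii).

\smallskip\noindent\emph{Step 3: ping-pong.}
By Step 2, two independent elements of law $\mu^{*m}$ form an $m$-good pair with probability tending to $1$. This law is invariant under inversion. So for some $m$ there are $g_1,\dots,g_4\in G$ such that $(g_i,g_j)$ and $(g_i^{-1},g_j^{-1})$ are $m$-good for all $i\ne j$. Put
\[
a_1=g_1g_2^{-1},\qquad a_2=g_3g_4^{-1},\qquad T=\sigma\ell m,\qquad T'=\sigma'\ell m .
\]

A reduced word $w$ of length $k\ge1$ in $a_1,a_2$ expands to a word $h_1\cdots h_{2k}$ in the $g_j^{\pm1}$. In the expanded word the exponents alternate and consecutive subscripts differ. Hence every pair $(h_i^{-1},h_{i+1})$ is $m$-good. Put $x_i=h_1\cdots h_io$. For every $\eta\in M$ we have
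\begin{equation}\label{e:step}
b_\eta(x_i)-b_\eta(x_{i-1})\ge T\quad\Longrightarrow\quad b_\eta(x_{i+1})-b_\eta(x_i)\ge T'.
\end{equation}
Indeed, this is condition (ii) for the point $(h_1\cdots h_i)^{-1}\eta\in M$.

The element $h_1$ is the second entry of an $m$-good pair. So by (i) and (ii), some $\eta\in M$ has $b_\eta(x_1)\ge T'$. By \eqref{e:step}, all increments of this $b_\eta$ are at least $T'$. Hence $d(o,wo)\ge2kT'$, and $a_1,a_2$ freely generate a Schottky subgroup.

\smallskip\noindent\emph{Step 4: half-planes.}
Let $M=\partial X$. After conjugating, we may assume that $w$ is cyclically reduced, of length $k$. Then $\tau(w)\ge2kT'$. Apply \eqref{e:step} along the infinite word $www\cdots$. For each $\eta$, either all increments are less than $T$, or they are eventually all at least $T'$. So $b_\eta(w^jo)/j$ cannot converge to a number in $(2kT,2kT')$.

Suppose that an axis of $w$ bounds a flat half-plane. Then the points at infinity of that half-plane realize every limit $\tau(w)\cos\theta$ with $0\le\theta\le\pi$. This is a contradiction.
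\end{proof}

\section{The gap in non-affine type}\label{s:walls}

In this section $W$ is irreducible, infinite and not affine.

Let $s_1s_2\cdots$ be an infinite reduced word. Let $H_i$ be the wall between the chambers $s_1\cdots s_{i-1}$ and $s_1\cdots s_i$, and let $r_i$ be its reflection. For $i<j$, either $H_i$ meets $H_j$ or $\overline{H_j^+}\subset H_i^+$. In the second case we write $i\prec j$. This is a strict partial order. By (W2), the indices split into at most $q$ chains for $\prec$.

\begin{lemma}\label{l:walls}
Suppose that every $s\in S$ occurs infinitely often in the word. Then there is $i_0$ such that for every $i\ge i_0$:
\begin{enumerate}[\rm(1)]
\item $i\prec j$ for all but finitely many $j$;
\item for some $j\succ i$, only finitely many walls of $\Sigma$ meet both $H_i$ and $H_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix a partition of the indices into finitely many chains, and choose $i_0$ beyond all the finite chains. For an infinite chain $A$ of the partition, the groups $\Pc(\{H_i:i\in A,\ i\ge m\})$ stabilize as $m\to\infty$ to a nontrivial parabolic subgroup $P_A$.

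For infinite chains $A,A'$, write $A\preceq A'$ if each $i\in A$ satisfies $i\prec j$ for some $j\in A'$. It suffices to show that this relation always holds.

Suppose that $A\preceq A'\preceq A$. Given any tail of one chain, every sufficiently late wall of the other chain is nested between two walls of that tail. So $P_A=P_{A'}$ by (W3).

Suppose that $A\not\preceq A'$. By transitivity, for all large $i\in A$ the wall $H_i$ meets every $H_j$ with $j\in A'$ and $j>i$. Choose a long, late, finite piece $\cH$ of $A$ with $\Pc(\cH^\circ)=\Pc(\cH)=P_A$. Then choose a long finite piece $\cH'$ of $A'$ that comes after $\cH$ and has $\Pc(\cH')=P_{A'}$. By (W4),
\begin{equation}\label{e:grid}
\text{either $P_A=P_{A'}$ is affine, or $P_A$ centralizes $P_{A'}$.}
\end{equation}

Thus any two of the groups $P_A$ are equal or centralize each other. For large $m$, every $r_i$ with $i>m$ lies in one of them. These reflections generate
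\[
(s_1\cdots s_m)\langle s_{m+1},s_{m+2},\dots\rangle(s_1\cdots s_m)^{-1}=W.
\]
Hence each $P_A$ is normal in $W$. A nontrivial normal parabolic subgroup of an irreducible Coxeter group is the whole group, so $P_A=W$ for every $A$. Since $W$ is neither affine nor abelian, \eqref{e:grid} is impossible. This proves (1).

(2) Let $V$ be the canonical representation of $W$, with basis $(e_s)_{s\in S}$ and invariant form $B$ satisfying $B(e_s,e_s)=1$. Let $\beta_k=s_1\cdots s_{k-1}e_{s_k}$ be the positive root of $H_k$.

By (1), there is a finite interval $I$ of indices in which every letter occurs and such that $i\prec k$ for all $k\in I$. The roots $\beta_k$ with $k\in I$ span $V$. Indeed, after translating the first chamber of the interval to $1$, the roots at the first occurrences of the letters form a triangular system. By (1) again, there is $j$ with $k\prec j$ for all $k\in I$.

A wall that meets $H_i$ and $H_j$ is connected, so it meets every $H_k$ with $k\in I$. Let $\gamma$ be its positive root. The reflections in two walls that meet lie in a common conjugate of a finite standard parabolic subgroup. So the numbers $B(\gamma,\beta_k)$, $k\in I$, lie in a finite set that depends only on $(W,S)$.

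Suppose that there are infinitely many such walls. Then two of their roots $\gamma\ne\gamma'$ give the same numbers, so $\nu=\gamma-\gamma'$ lies in the radical of $B$. Thus $W$ fixes $\nu$, and $B(\gamma,\gamma')=1$. The product of the two reflections satisfies $r_\gamma r_{\gamma'}\gamma=\gamma+2\nu$. Therefore $\gamma+2m\nu$ is a root for every $m\in\Z$.

Every root is positive or negative. So, after a change of sign, all coordinates $\nu_s$ are nonnegative. They are all positive, by irreducibility and the equations $B(e_s,\nu)=0$. These equations also give
\[
B(x,x)=-\frac12\sum_{s\ne s'}B(e_s,e_{s'})\,\nu_s\nu_{s'}\Bigl(\frac{x_s}{\nu_s}-\frac{x_{s'}}{\nu_{s'}}\Bigr)^2\ge0\qquad(x\in V).
\]
So $B$ is positive semidefinite and degenerate. This means that $W$ is affine, a contradiction.
\end{proof}

We now attach a word to a ray $\rho$ from $o$ in $X$. Its image $\bar\rho=\pi_{C_0}\circ\rho$ is a ray in $\Sigma$. Let $C_t$ be the projection of $C_0$ onto the residue of chambers containing $\rho(t)$.

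An apartment containing $C_0$ and $\rho(u)$ contains $\rho([0,u])$ and every $C_t$ with $t\le u$. In this apartment, the walls between $C_0$ and $C_t$ are exactly those that separate $o$ from $\rho(t)$. This set of walls increases with $t$, because closed half-spaces are convex. Hence all the $C_t$ lie on an infinite minimal gallery starting at $C_0$.

Let $s_1s_2\cdots$ be the type of this gallery. The walls separating $\bar o$ from $\bar\rho(t)$ form an initial segment of the corresponding sequence $H_1,H_2,\dots$. Call $\rho$ \emph{filling} if every $s\in S$ occurs infinitely often in the word. This does not depend on the choice of gallery, since all reduced words for an element of $W$ use the same letters. A ray that is not filling stays within bounded distance of a proper residue.

\begin{proposition}\label{p:gap}
There is $\sigma_0\in(0,1)$, depending only on $(W,S)$, such that every filling ray has a $(\partial X,\sigma_0)$-gap.
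\end{proposition}

\begin{proof}
Put $\kappa=1/(2q\lambda^2)$, and choose $\sigma_0<1$ with $\sqrt{1-\sigma_0^2}<\kappa$. We first show that for every large $t$ there is $K$ such that, for all $z\in\Sigma$ and all $u\ge t$,
\begin{equation}\label{e:gap}
d(z,\bar\rho(t))-d(z,\bar o)\ge\sigma_0t\quad\Longrightarrow\quad d(z,\bar\rho(u))-d(z,\bar\rho(t))\ge u-K .
\end{equation}

\smallskip\noindent\emph{Step 1: all such $z$ lie behind one wall.}
Let $m=\#(\bar o,\bar\rho(t))$. The set $\{1,\dots,m\}$ contains a chain with at least $m/q$ elements. Let $i$ be its last element, and put $H=H_i$. Every point of $\overline{H^+}$ is separated from $\bar o$ by the other walls of the chain. By (W1), for large $t$ we therefore have
\[
i\ge i_0,\qquad \bar\rho(t)\in H^+,\qquad d(\bar o,\overline{H^+})\ge\kappa t .
\]

Let $z$ satisfy the hypothesis of \eqref{e:gap}. Let $\theta$ be the comparison angle at $\bar\rho(t)$ between $z$ and $\bar o$. Then $d(z,\bar o)\ge d(z,\bar\rho(t))-t\cos\theta$, so $\cos\theta\ge\sigma_0$. Let $p$ be the point of $[\bar\rho(t),z]$ at distance $\sigma_0t$ from $\bar\rho(t)$. By comparison,
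\[
d(\bar o,p)^2\le t^2+\sigma_0^2t^2-2\sigma_0t^2\cos\theta\le(1-\sigma_0^2)t^2<\kappa^2t^2 .
\]
So $p\notin\overline{H^+}$. Since $\overline{H^+}$ is convex and contains $\bar\rho(t)$, it follows that $z\in H^-$.

\smallskip\noindent\emph{Step 2: a bottleneck.}
Apply Lemma~\ref{l:walls}(2) twice. We obtain $i\prec j\prec k$ such that, with $H'=H_j$ and $H''=H_k$, only finitely many walls meet both $H'$ and $H\cup H''$. Fix points $y\in H$, $y'\in H'$ and $y''\in H''$.

Let $x\in H$ and $x''\in H''$, and let $x'\in[x,x'']\cap H'$. We bound $d(x',y')$ independently of $x$ and $x''$.

Let $L$ be a wall separating $x'$ from $y'$. Then $L$ meets $H'$. The closed side of $L$ containing $y'$ is convex, so at least one of $x,x''$ lies in the same open side as $x'$. If $L$ misses $H\cup H''$, then all of $H$ or all of $H''$ lies in that open side. In that case $L$ separates $y'$ from $y$ or from $y''$.

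So $L$ belongs to a finite set of walls that does not depend on $x$ and $x''$. By (W1), $d(x',y')\le K_0$ for some constant $K_0$.

Now let $u$ be so large that $\bar\rho(u)\in (H'')^+$. By Step 1, the segment $[z,\bar\rho(u)]$ meets $H$ and $H''$, so it contains such a point $x'$. Hence
\begin{align*}
d(z,\bar\rho(u))&=d(z,x')+d(x',\bar\rho(u))\\
&\ge d(z,\bar\rho(t))+(u-t)-2\bigl(K_0+d(y',\bar\rho(t))\bigr).
\end{align*}
The remaining values of $u$ form a bounded set and are covered by enlarging $K$. This proves \eqref{e:gap}.

\smallskip\noindent\emph{Step 3: transfer to the building.}
Let $z\in X$ and $u\ge t$. Choose an apartment $\mathcal A$ containing $C_0$ and $\rho(u)$. Retract $z$ onto $\mathcal A$ from the chamber $C_t$, and let $\bar z\in\Sigma$ be the image of the resulting point under $\pi_{C_0}$. Then
\[
d(\bar z,\bar\rho(t))=d(z,\rho(t)),\qquad d(\bar z,\bar o)\le d(z,o),\qquad d(\bar z,\bar\rho(u))\le d(z,\rho(u)).
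\]
Therefore \eqref{e:gap} also holds in $X$, for the ray $\rho$ and with the same $K$.

Finally, suppose that $b_\eta(\rho(t))>\sigma_0t$. Let $z$ tend to $\eta$ along a ray. The hypothesis of \eqref{e:gap} eventually holds. In the limit we get $b_\eta(\rho(u))\ge b_\eta(\rho(t))+u-K\ge u-K$.
\end{proof}

\section{Positive drift on buildings}\label{s:positive}

In this section $G$ is finitely generated and type-preserving, and $\ell>0$. Write $\xi=\xi(\omega_1,\omega_2,\dots)$ for the endpoint of the limit ray. Almost surely,
\begin{equation}\label{e:shift}
\xi(\omega_1,\omega_2,\dots)=Z_m\,\xi(\omega_{m+1},\omega_{m+2},\dots).
\end{equation}

\begin{lemma}\label{l:filling}
Let $W$ be irreducible, infinite and not affine. If $G$ stabilizes no proper residue, then the limit ray is almost surely filling.
\end{lemma}

\begin{proof}
We may assume that $\Delta$ is countable. To see this, start with the orbit $GC_0$. For each pair of chambers, adjoin an apartment containing them, together with its $G$-translates. Repeat countably often. The result is a countable invariant subbuilding with no invariant proper residue. Its realization is closed and convex, so it contains the limit rays.

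Say that a residue \emph{confines} $\eta\in\partial X$ if a ray to $\eta$ stays within bounded distance of it. Let $R$, of type $J$, have minimal rank among the residues confining $\eta$. Then $J\ne\varnothing$. Also $J$ has no spherical component, since deleting such a component gives a smaller residue at finite Hausdorff distance.

Let $R'$, of type $J'$, be another residue of minimal rank confining $\eta$. For chambers $C\in R$ and $C'\in R'$, the gate property gives $d(C,\proj_RC')\le d(C,C')$ in the gallery metric. So $\proj_RR'$ also confines $\eta$. This projection is a residue of type $J\cap wJ'w^{-1}$, where $w$ is the shortest element of $\delta(R,R')$ \cite[\S5.3]{AB08}. Minimality gives $J=wJ'w^{-1}$.

By (W5), $J=J'$, and $R$ and $R'$ lie in the same residue of type $J\cup J^\perp$. Call this residue $R(\eta)$. It depends only on $\eta$, so $R(g\eta)=gR(\eta)$. Since $W$ is irreducible, $R(\eta)$ is proper whenever $J\ne S$.

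Now $R(\xi)$ is a random variable with values in a countable $G$-set. By \eqref{e:shift}, its law $\nu$ satisfies
\[
\nu(R)=\sum_g\mu(g)\,\nu(g^{-1}R).
\]
On each orbit $\nu$ attains a maximum, so by this equation it is constant on the orbit. Thus $\nu$ is $G$-invariant.

By \eqref{e:shift} again, the conditional law of $R(\xi)$ given $\omega_1,\dots,\omega_m$ is $Z_m\nu=\nu$. So $R(\xi)$ is independent of $(\omega_1,\dots,\omega_m)$ for every $m$. Being a function of the $\omega_i$, it is almost surely constant. Its value is $G$-invariant, and is therefore $\Delta$. Hence almost surely no proper residue confines $\xi$, and the limit ray is filling.
\end{proof}

\begin{lemma}\label{l:affine}
Let $X$ be a Euclidean building in the sense of \cite{KL}, and let $G$ preserve the types of directions. If $\ell>0$, then $G$ contains a Schottky subgroup.
\end{lemma}

\begin{proof}
By \eqref{e:shift}, the type of $\xi$ is invariant under the shift, so it is almost surely constant. Represent it by a unit vector $v$ in the model apartment. Let $M\subseteq\partial X$ be the set of points of this type.

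At any point of $X$, the angle between two directions of this type lies in the finite set of angles $\angle(v,wv)$, where $w$ ranges over the finite Weyl group. This is the angle rigidity axiom of \cite[\S4.1]{KL}. Choose $\sigma_0\in(0,1)$ such that $-\cos\theta\le\sigma_0$ for every $\theta\ne\pi$ in this set.

Let $\rho$ be a ray from $o$ that ends in $M$. Let $\eta\in M$ satisfy $b_\eta(\rho(t))>\sigma_0t$. By convexity, the right derivative of $b_\eta\circ\rho$ at $t$ exceeds $\sigma_0$. By the first variation formula, this derivative is at most $-\cos\angle_{\rho(t)}(\eta,\rho(\infty))$. So that angle is $\pi$, and the two rays from $\rho(t)$ form a geodesic line. Hence
\[
b_\eta(\rho(u))=b_\eta(\rho(t))+u-t\ge u-t\qquad(u\ge t).
\]
Thus $\rho$ has an $(M,\sigma_0)$-gap, and Proposition~\ref{p:criterion} applies.
\end{proof}

\begin{proposition}\label{p:positive}
A finitely generated type-preserving group with positive drift on a building of finite rank contains a Schottky subgroup.
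\end{proposition}

\begin{proof}
Both the hypothesis and the conclusion can be read in the gallery metric, from any base chamber. We use induction on the rank.

If $G$ stabilizes a proper residue, apply induction to that residue, which is isometrically embedded. If $W$ is reducible, then $\Delta$ is a product of two buildings of smaller rank. The group acts on each factor, and gallery distances add. So the drift is positive on one factor, and a Schottky subgroup for that factor is a Schottky subgroup for $\Delta$.

In the remaining case $W$ is irreducible and there is no invariant proper residue. The group $W$ is infinite because $\ell>0$. If $W$ is affine, apply Lemma~\ref{l:affine} to the usual Euclidean realization. Otherwise, Lemma~\ref{l:filling} and Proposition~\ref{p:gap} show that Proposition~\ref{p:criterion} applies with $M=\partial X$.
\end{proof}

\section{Zero drift}\label{s:zero}

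Let a finitely generated group $G$ act on a complete CAT(0) space $X$ of geometric dimension at most $n$. A \emph{descendant} of $(X,o)$ is a pointed $G$-space obtained from it by finitely many operations of the following two kinds.
\begin{itemize}
\item Replace $(Y,y)$ by a nonempty closed convex invariant subset, based at the projection of $y$.
\item Replace $(Y,y)$ by an ultralimit of the sequence $(Y,c(j))_{j\ge1}$, where $c$ is a ray from $y$ whose endpoint is fixed by $G$.
\end{itemize}
In the second operation, the function $t\mapsto d(c(t),gc(t))$ is convex and bounded, hence nonincreasing. So $G$ acts on the ultralimit.

Every descendant $(Y,y)$ has the following properties.
\begin{enumerate}
\item[(D1)] $Y$ is a complete CAT(0) space of geometric dimension at most $n$.
\item[(D2)] $d(y,gy)\le d(o,go)$ for all $g\in G$.
\item[(D3)] For each $y'\in Y$, each finite $E\subseteq G$ and each $\varepsilon'>0$, some $x\in X$ satisfies $d(x,gx)<d(y',gy')+\varepsilon'$ for all $g\in E$.
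\item[(D4)] If $X$ satisfies $(*)$, then so does $Y$, with the same constants.
\end{enumerate}
The first operation preserves (D2)--(D4) because the projection is equivariant and $1$-Lipschitz. The second preserves (D2) by the monotonicity just noted. It preserves (D3) because one can use a suitable term of a sequence representing $y'$. It preserves (D4) because one can apply $(*)$ to each term of a representing sequence.

The next lemma follows the reduction in \cite[\S2.1]{HIJKW}, except that we keep the Euclidean factors that split off.

\begin{lemma}\label{l:flat}
If $\ell=0$, then some descendant is a Euclidean space. On every Euclidean descendant, each $g\in G$ has the same translation length as on $X$.
\end{lemma}

\begin{proof}
Let $k$ be maximal such that some descendant splits as $\R^k\times Y$, with $G$ acting diagonally and by translations on $\R^k$. Such a $k$ exists, since $k=0$ is allowed and (D1) gives $k\le n$.

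Suppose that $G$ fixes a point of $\partial Y$. Let $c$ be the ray in $Y$ from the base point to that point. The second operation gives a descendant $\R^k\times Y'$. The space $Y'$ contains the line $t\mapsto(c(j+t))_j$. All $G$-translates of this line are parallel to it and have the same orientation. Its parallel set is closed, convex and invariant. It splits as $\R\times Y''$ \cite[II.2.14]{BH}, and $G$ acts on it diagonally and by translations on $\R$. This contradicts the maximality of $k$.

So $G$ fixes no point of $\partial Y$. By (D2), the drift on $Y$ is zero. By (R2), $Y$ contains an invariant flat. The product of this flat with $\R^k$ is a Euclidean descendant.

Let $(F,y)$ be any Euclidean descendant, with translation length $\tau_F$. Using (D3) and then (D2), we get
\[
\tau(g)\le\tau_F(g)=\lim_j\frac{d(y,g^jy)}j\le\lim_j\frac{d(o,g^jo)}j\le\tau(g).\qedhere
\]
\end{proof}

\begin{proposition}\label{p:zero}
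Let $G$ be a finitely generated type-preserving group with zero drift on a building of rank $n$. Then there are homomorphisms $\chi\colon G\to\GL_n(\F_3)$ and $\phi\colon\ker\chi\to\R^n$ such that $\ker\phi$ is locally bounded and $\|\phi(g)\|=\tau(g)$ for all $g\in\ker\chi$.
\end{proposition}

\begin{proof}
Let $F\cong\R^k$ be a Euclidean descendant of least dimension, and let $\psi\colon G\to\Isom(F)$ be the action. By Lemma~\ref{l:margulis} and (D4), the space $F$ satisfies $(*)$.

Choose an affine basis $x_0,\dots,x_k$ of $F$ so spread out that it remains an affine basis when each point is moved by at most $D$. If $g$ moves every $x_i$ by less than $\varepsilon$, then by $(*)$ it fixes an affine basis, so $\psi(g)=1$. Hence $\psi(G)$ is discrete.

By Bieberbach's theorems, a discrete group of Euclidean isometries acts cocompactly on some invariant affine subspace. By minimality this subspace is $F$. So the translations in $\psi(G)$ form a lattice, and the linear parts form a finite subgroup of $\GL_k(\Z)$. By Minkowski's lemma, this finite group injects into $\GL_k(\F_3)\le\GL_n(\F_3)$. This defines $\chi$.

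Each $g\in\ker\chi$ acts on $F$ as translation by a vector $\phi(g)\in\R^k\subseteq\R^n$. Lemma~\ref{l:flat} gives $\|\phi(g)\|=\tau(g)$.

Finally, a finite set $E\subseteq\ker\phi$ fixes $F$ pointwise. By (D3), its elements all move some point of $X$ by less than $\varepsilon$. By $(*)$, they have a common fixed point in $X$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{A}]
The two alternatives exclude each other. If both held, the intersection of $G_0$ with a Schottky subgroup would contain a nontrivial commutator $g$. Then $\tau(g)>0$, but $\phi(g)=0$.

Suppose that (a) fails. After passing to a subgroup of index at most $n!$, we may assume that $G$ is type-preserving. By Proposition~\ref{p:positive}, every finitely generated subgroup $L\le G$ has zero drift. Let $\chi_L$ and $\phi_L$ be given by Proposition~\ref{p:zero}.

Choose an ultrafilter $\mathcal U$ on the set of finitely generated subgroups that contains $\{L:g\in L\}$ for every $g\in G$. Define
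\[
\chi(g)=\lim_{\mathcal U}\chi_L(g),\qquad G_0=\ker\chi,\qquad \phi(g)=\lim_{\mathcal U}\phi_L(g)\quad(g\in G_0).
\]
The first limit exists because $\GL_n(\F_3)$ is finite. For $g\in G_0$, the vector $\phi_L(g)$ is defined for $\mathcal U$-almost all $L$ and has norm $\tau(g)$. So the last limit exists too.

Both maps are homomorphisms. We have $[G:G_0]\le3^{n^2}$ and $\|\phi(g)\|=\tau(g)$. By $(*)$, the inequality $\tau(g)<\varepsilon$ implies $\tau(g)=0$, so $\phi$ has discrete image.

A finite subset of $\ker\phi$ lies in $\ker\chi_L$ for some $L$. Its elements have translation length zero, so it lies in $\ker\phi_L$. It therefore has a common fixed point. Thus (b) holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
(1) Apply Theorem~\ref{A} to the subgroup. Under the first hypothesis, locally bounded subgroups are locally finite. Under the second they are finite, and a finite-by-$\Z^k$ group is virtually $\Z^k$.

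(3) Since $\tau$ vanishes on $G$, alternative (b) holds with $\phi=0$. The group $G_0$ is finitely generated, so it fixes a point. Hence $G$ has a bounded orbit, and fixes a point.

(2) The Kac--Moody group acts on the building $\Delta_+\times\Delta_-$, the product of the two halves of its twin building. We use two standard facts \cite{Rem}. First, the stabilizer of a spherical residue of $\Delta_\pm$ acts on that residue through a subgroup of an adjoint split semisimple group over the ground field. Second, the stabilizer of a pair of chambers of opposite signs is conjugate to some $B_+\cap wB_-w^{-1}$, where $B_\pm$ are the standard Borel subgroups. This intersection is the semidirect product of the torus and a nilpotent group, so it is solvable.

Thus the stabilizer of a spherical residue of $\Delta_+\times\Delta_-$ has a solvable normal subgroup with linear quotient. By \cite{Tit}, each of its finitely generated subgroups contains $F_2$ or is virtually solvable.

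By Theorem~\ref{A}, a subgroup that contains no $F_2$ is therefore virtually (locally virtually solvable)-by-abelian. In particular it is elementary amenable. A finitely generated torsion subgroup fixes a point by (3). So it is virtually solvable, and hence finite.

(4) Let $Q\ne1$ be a normal subgroup that contains no $F_2$. We find an element $z\ne1$ with finite conjugacy class in $G$. This is clear if $Q$ is finite.

Otherwise, $Q$ is finitely generated by (1). So it has a characteristic subgroup $Q_0$ of finite index on which the map $\phi$ of Theorem~\ref{A} is defined. This map has finite kernel and discrete image. Hence $Q_0$ has only finitely many elements of each translation length. Conjugation preserves $\tau$, so any $z\in Q_0\smallsetminus\{1\}$ will do.

There are finitely many orbits of chambers, and $d(gC,zgC)=d(C,g^{-1}zgC)$ in the gallery metric. So $z$ has bounded displacement. This contradicts the theorem of Abramenko and Brown \cite{AB09}.
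\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
If the drift were zero, Proposition~\ref{p:zero} and $(*)$ would give alternative (b). So the drift is positive. By Lemma~\ref{l:filling} and Proposition~\ref{p:gap}, Proposition~\ref{p:criterion} applies with $M=\partial X$. The nontrivial elements of the resulting Schottky subgroup are hyperbolic, and so they have rank one.

A group that acts properly on a proper CAT(0) space and contains a rank one element is virtually cyclic or acylindrically hyperbolic \cite{Sis,Osi}. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
If $\ell>0$, apply Lemma~\ref{l:affine}. If $\ell=0$, let $F$ be a Euclidean descendant given by Lemma~\ref{l:flat}. It is an invariant flat in an iterated ultralimit of $X$. That ultralimit is a Euclidean building with the same finite Weyl group \cite[Theorem 5.1.1]{KL}, and $G$ preserves the types of directions in it.

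By angle rigidity, the sphere $\partial F$ has only finitely many points of each type. So the linear parts of the action on $F$ have finite orbits, and they form a finite group. A finite-index subgroup therefore acts on $F$ by translations. This defines $\phi$, and $\tau(g)=\|\phi(g)\|$ by Lemma~\ref{l:flat}.

Isometries of $X$ are semisimple \cite[Corollaire 4.2]{Par}, so every element of $\ker\phi$ is elliptic. By \cite[Theorem B]{Sch}, a finitely generated group consisting of elliptic isometries of a Euclidean building fixes a point, provided that its linear image on the Euclidean factor is finite. That proviso holds here, again by angle rigidity. So $\ker\phi$ is locally bounded.
\end{proof}

This last step is the only use of the preprint \cite{Sch} in our proofs.

\end{document}
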